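\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\str}{Tr_s}
\DeclareMathOperator{\LIM}{LIM}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\title[An equivariant comparison of higher torsions]{An equivariant higher Cheeger-M\"uller/Bismut-Zhang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a finite group act on the closed fibers of a smooth fibration and on a unitarily flat vector bundle over its total space. Using invariant framed functions, we construct an equivariant Igusa-Klein torsion form. We prove that it differs from the equivariant Bismut-Lott torsion form by an explicit characteristic class of the fixed point set. We assume neither a fiberwise Morse function, nor an orientation, nor any condition on the fiberwise cohomology. The formula extends to compact Lie groups.
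\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of Cheeger \cite{c} and M\"uller \cite{m}, extended by Bismut and Zhang \cite{bz}, expresses the Ray-Singer torsion of a closed manifold in combinatorial terms. Versions for finite group actions are due to Lott and Rothenberg \cite{lr}, L\"uck \cite{lu}, and Bismut and Zhang \cite{bz2}. Bunke \cite{bu} treated compact Lie groups through their elements of finite order.

For fibrations, the two sides become the analytic torsion form of Bismut and Lott \cite{bl} and the Igusa-Klein torsion \cite{ig}. Bismut and Goette \cite{bg} made the analytic torsion form equivariant. They computed it when there is an invariant fiberwise Morse function whose gradient is Morse-Smale in every fiber. Goette \cite{g1,g2} removed the Morse-Smale condition in the absence of a group action. The existence of a fiberwise Morse function remains a serious restriction: a circle bundle with non-zero rational Euler class has none.

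Puchol, Zhang and Zhu \cite{pzz} avoided Morse functions by verifying the axioms of Igusa \cite{ig2} and Ohrt \cite{ohrt}. They compared the two torsions for trivial coefficients, oriented fibers and unipotent fiberwise cohomology, and for certain flat bundles with finite holonomy. Fu and Zhang \cite{fz} extended this to holonomy in a finite subgroup of $\mathrm{GL}_n(\mathbb{Q})$. Puchol and Yan \cite{py} allowed birth-death points. Under a transversality condition, they obtained a formula for the difference between a unitarily flat bundle and a trivial one. None of these works involves a group action.

In this paper we prove the comparison formula for arbitrary fiberwise actions and unitarily flat coefficients. It extends the formula of \cite{pzz} to every element of the group. For such coefficients, it also frees the equivariant theory of \cite{bg} from the Morse and Morse-Smale hypotheses.

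\medskip
\noindent\textbf{Equivariant analytic torsion form.}
Let $\pi:M\to S$ be a smooth fibration over a compact manifold, with closed fiber $Z$ of dimension $n$. Let $G$ be a compact Lie group acting on $M$ and preserving each fiber. Let $F$ be a $G$-equivariant flat complex vector bundle over $M$ with an invariant flat Hermitian metric $g^F$. Choose an invariant horizontal distribution $T^HM$ and an invariant metric $g^{TZ}$, and give $H=H^\bullet(Z,F)$ the $L^2$-metric. For $g\in G$, we denote by $\T_g$ the part of positive degree of the equivariant analytic torsion form of \cite{bg}. We denote by $M_g$ the fixed point set of $g$, and by $Z_g$ its fiber.

Let $W$ be a real vector bundle on which $g$ acts fiberwise, and let $W^\alpha\subseteq W\otimes\C$ be the eigenbundle for $e^{i\alpha}$. Let $L(\alpha,s)=\sum_{j\geqslant1}e^{ij\alpha}j^{-s}$ be the Lerch function. For $k\geqslant1$, set
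\begin{equation}
J_g(W)^{[2k]}=\frac12\sum_\alpha\frac{\partial L}{\partial s}(\alpha,-k)\,\mathrm{ch}(W^\alpha)^{[2k]}\;,\qquad
\nu_k=\frac{4^k(k!)^2}{(2k+1)!}\;.
\end{equation}
These are the additive genus ${}^0\!J_g$ and the Chern normalization of \cite{bg}.

\medskip
\noindent\textbf{Equivariant topological torsion form.}
Suppose that $G$ is finite. Then $M$ carries an invariant framed function (Proposition \ref{prop-framed}). Its critical points span a family of Thom-Smale complexes, with a flat superconnection that is triangular with respect to the critical values. The torsion of this finite dimensional object, taken relative to the metric on $H$, is a form $\T_g^\tp$ on $S$ (Definition \ref{def-top}). This is the equivariant version of Goette's description \cite{g1,g2} of the Igusa-Klein construction, with birth-death points included.

\medskip
\noindent\textbf{Comparison formula.}

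\begin{thm}\label{thm-main}
Let $G$ be finite. For every $g\in G$ and $k\geqslant1$, the form $\T_g-\T_g^\tp$ is closed, and
\begin{equation}\label{eq-main}
\nu_k\big[\T_g-\T_g^\tp\big]^{[2k]}
=\Big[\int_{Z_g}e(TZ_g)\,\tr^F[g]\,J_g\big(TZ|_{M_g}\big)\Big]^{[2k]}\in H^{2k}(S,\C)\;.
\end{equation}
In particular, modulo exact forms, $\T_g^\tp$ does not depend on the framed function or on the other choices in its construction.
\end{thm}

Averaging \eqref{eq-main} over $G$ gives the comparison formula for the family of orbifolds $M/G$.

\begin{thm}\label{thm-lie}
Let $G$ be a compact Lie group and $g\in G$. Let $g_j\to g$ be elements of finite order in the closure of $\langle g\rangle$. Then $\T^\tp_{g_j}$ converges modulo exact forms to a limit $\T_g^\tp$ that is independent of the sequence, and \eqref{eq-main} holds.
\end{thm}

The main content of these theorems is the case $g\neq1$. For $g=1$, the right-hand side of \eqref{eq-main} is the Miller-Morita-Mumford term of \cite{pzz}. If $H$ is filtered with unitary factors, adding the correction form of \cite[\S1.2]{pzz} turns $\T_1$ and $\T_1^\tp$ into classes $\tau^{\mathrm{BL}}$ and $\tau^\tp$. In the cases covered by \cite[Thms. 0.1, 0.2]{pzz}, comparing the two formulas gives
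\[
\nu_k\,\tau_k^\tp=-\frac{k!}{(2\pi)^k}\,\tau_k^{\mathrm{IK}}\;.
\]
So $\T^\tp_g$ does extend the invariant that appears there.

Two things are not done here. We work throughout with the superconnection description of the topological torsion, and do not compare it directly with Igusa's simplicial construction in the remaining cases. We also do not treat non-unitary $F$, which \cite{bg} allows in the Morse-Smale case.

\medskip
\noindent\textbf{Outline of the proof.}
We apply the Witten deformation, with parameter $T$, to the mapping cone of the map from the Thom-Smale complex to the de Rham complex. The cone is acyclic. A topological argument bounds its spectrum below by $e^{-C\e T}$ with $\e$ arbitrarily small, even at birth-death points. This crude bound is enough to localize $\T_g-\T_g^\tp$ on $M$.

We then take the constant term as $T\to\infty$. By parity and duality, regular points contribute nothing. Birth-death points contribute nothing either, and Morse points contribute a universal characteristic class. We identify this class on sphere bundles.

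Taking a constant term, using parity and comparing with models is the method of Burghelea, Friedlander and Kappeler \cite{bfk} for a single manifold. Agmon estimates near birth-death points were used in \cite{py}. The continuation of a critical pair beyond its death follows \cite{ig}.

\medskip
\noindent\textbf{Notations.}
The component of degree $j$ on $S$ is denoted by $[j]$, the supertrace by $\str$, and the number operator by $N$. The map $\varphi$ multiplies $j$-forms by $(2\pi i)^{-j/2}$. We write $\equiv$ for equality modulo exact forms. It can be tested on smooth cycles, so it passes to uniform limits. Positive constants $c,C$ are independent of $\e$ and $T$. Constants implicit in $O(\cdot)$ may depend on $\e$.

\section{Preliminaries}

\subsection{Transgression forms}

We use the formalism of \cite{bl,bg}. Let $E$ be a graded $G$-vector bundle over $S$. It may have finite rank, be the bundle $\F=\Omega^\bullet(Z,F)$, or be a direct sum of these. Let $A$ be an invariant flat superconnection of total degree $1$ on $E$. On $\F$ we take $A=d^M$. An invariant metric $g^E$ determines the adjoint $A^*$ and the odd endomorphism $X=\frac12(A^*-A)$. The operator $X^{[0]}$ is skew-adjoint, and $X^{[>0]}$ is bounded.

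Set $h(z)=ze^{z^2}$ and $h_m(z)=z(1-z^2)^{-m}$, where $m$ is a fixed large integer. For a path $p=(g^E_u)$ of metrics, set
\begin{equation}
\beta_h(p)=\frac12\int\str\Big[g\,(g_u^E)^{-1}\frac{\partial g_u^E}{\partial u}\,h'(X_u)\Big]du\;,
\end{equation}
and define $\beta_{h_m}(p)$ likewise. The form $\str[g\,h(X)]$ is closed, also on the product of $S$ with a space of metrics, and the integrand above is its $du$-component. Hence $d\beta_h(p)$ is the difference of the values of this form at the two ends of $p$. Homotopic paths give the same form modulo exact forms.

If $q$ is an even function, then
\begin{equation}\label{eq-even}
\str[g\,q(X)]^{[>0]}=0\;.
\end{equation}
Indeed, when $X^{[>0]}$ is rescaled, the derivative of $\str[g\,q(X)]$ is the supertrace of a supercommutator.

For the metric $t^Ng^E$, the operator $X_t$ is conjugate to $\sum_jt^{(1-j)/2}X^{[j]}$. With $z=t^{-1/2}$, a path $t\mapsto t^Ng^E$ therefore gives
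\begin{equation}\label{eq-radial}
\beta_{h_m}^{[2k]}=\int z^{2k}\str\big[gN\,h_m'(X/z)\big]^{[2k]}\frac{dz}{z}\;.
\end{equation}
Since $h_m'(z)=\Gamma(m)^{-1}\int_0^\infty r^{m-1}e^{-r}h'(\sqrt r z)\,dr$, we also have
\begin{equation}\label{eq-super}
\beta_{h_m}(p)^{[2k]}=\frac1{\Gamma(m)}\int_0^\infty r^{m+k-1}e^{-r}\beta_h(r^Np)^{[2k]}\,dr\;.
\end{equation}

Fix an invariant metric $g^H$ on the cohomology $H$ of $E$. The \emph{tail} at $g^E$ is the path $t^Ng^E$, $t\geqslant1$, followed by a path of metrics on the flat bundle $H$ from the Hodge metric to $g^H$.

\subsection{Analytic torsion form}\label{sub-an}

Let $g^\F$ be the $L^2$-metric. Let $p$ be the path $t^Ng^\F$, $0<t\leqslant1$, followed by the tail. Set
\[
\T_g(g^H)=-\varphi\,\beta_h(p)^{[>0]}\;.
\]
When $g^H$ is the $L^2$-metric, this is $\T_g$. We need the following results of Bismut and Goette \cite{bg}.

\begin{thm}\label{thm-bg}
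\textup{(a)} Equip $F$ with $e^{-2f}g^F$, where $f$ is any invariant function. As $t\to0$, we have $\str[g\,h(X_t)]^{[>1]}\to0$ and $\str[gNh'(X_t)]^{[>0]}=O(\sqrt t)$. As $t\to\infty$, both forms converge to the corresponding forms of $H$, with error $O(1/\sqrt t)$. The last statement also holds in finite rank.

\textup{(b)} Let $W\to S$ be a Euclidean $G$-vector bundle, and let $w$ be the rank of its $g$-fixed part. For the round sphere bundle $\mathbb S(W\oplus\R)$ with trivial coefficients,
\[
\nu_k\,\T_g^{[2k]}\equiv\big(1-(-1)^w\big)J_g(W)^{[2k]}\qquad(k\geqslant1)\;.
\]
\end{thm}

Part (a) contains their local index theorem; the odd characteristic form of $e^{-2f}g^F$ has degree $1$. Part (b) is their comparison formula for the height function.

By (a), $d\T_g(g^H)$ depends only on $g^H$. Applying this over $S\times[0,1]$, we see that $\T_g(g^H)$ is unchanged, modulo exact forms, when we vary $T^HM$ or $g^{TZ}$ or replace $g^F$ by $e^{-2f}g^F$. By \eqref{eq-super},
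\begin{equation}\label{eq-prop}
\beta_{h_m}(p)^{[2k]}\equiv\frac{\Gamma(m+k)}{\Gamma(m)}\,\beta_h(p)^{[2k]}\;.
\end{equation}
From now on, $k\geqslant1$ is fixed and $\beta$ stands for $\beta_{h_m}^{[2k]}$.

\subsection{Mapping cones}

Let $V$ have finite rank. Let $I:V\to E$ be an invariant $\Omega^\bullet(S)$-linear chain map of degree $0$ that induces an isomorphism on fiberwise cohomology. Give the cone $\mathscr C=E\oplus V[1]$ the metrics $g_\lambda=g^E\oplus\lambda^{-2}g^V$.

\begin{lem}\label{lem-cone}
If the tails of $E$ and $V$ end at the same metric $g^H$, then
\[
\beta(\text{tail at }g^E)-\beta(\text{tail at }g^V)\equiv
\beta\big(g_\lambda,\ 0<\lambda\leqslant1\big)+\beta(\text{tail at }g_1)\;.
\]
\end{lem}
\begin{proof}
In a unitary frame, the metric $t^Ng_\lambda$ gives
\[
X_{t,\lambda}=\sum_jt^{(1-j)/2}(X_\oplus+\lambda Y)^{[j]}\;,
\]
where $X_\oplus$ belongs to the direct sum and $Y$ has finite rank. Let $\Pi$ be the projection onto $V[1]$. The integrand in the $\lambda$-direction is $-\lambda^{-1}\str[g\Pi h_m'(X_{t,\lambda})]^{[2k]}$. By \eqref{eq-even}, it is smooth at $\lambda=0$. Apply Stokes' formula on $[1,t_1]\times[0,1]$ and let $t_1\to\infty$. Three edges give the asserted terms, except for the two paths on $H$.

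On the edge $t=t_1$, put $\mu=\lambda\sqrt{t_1}$. For fixed $\mu$,
\[
X_{t_1,\lambda}=\sqrt{t_1}\,X_\oplus^{[0]}+\mu Y^{[0]}+X_\oplus^{[1]}+O(t_1^{-1/2})\;.
\]
Its resolvent converges to that of its compression to $\ker X_\oplus^{[0]}$. This compression is the operator $X$ of the cone of $H(V)\to H(E)$, with parameter $\mu$.

The convergence is dominated. The trace is $O(\mu)$ for $\mu\leqslant1$. The cone with parameter $\lambda$ has a contraction of norm $O(1/\lambda)$, so the spectrum of $X^{[0]}_{t_1,\lambda}$ lies at a distance at least proportional to $\mu$ from $0$. As $X^{[>0]}_{t_1,\lambda}$ is uniformly bounded, the trace is $O(1/\mu)$ for $\mu\geqslant1$.

In the limiting cone, move both metrics to $g^H$. By Stokes' formula, this produces the two paths on $H$. For equal metrics, $X^2=(X^H)^2-\mu^2/4$, where $X^H$ is the operator of $(H,g^H)$. The integrand then vanishes by \eqref{eq-even}.
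\end{proof}

\section{Topological torsion form}

In this section, $G$ is finite.

\subsection{Invariant framed functions}\label{sub-framed}

A \emph{framed function} \cite{ig87,em} is a function $f:M\to\R$ whose fiberwise critical points are non-degenerate or of birth-death type, together with a framing of the negative eigenspaces of the Hessian. At a birth-death point, the framings of the two sheets agree, except that the sheet of higher index has one more vector, which spans the kernel. We require the births to be transversally unfolded, which is a generic condition. We also require $f$ and the framing to be $G$-invariant. The stabilizer of a critical point then acts trivially on the negative space and on the kernel.

\begin{prop}\label{prop-framed}
Invariant framed functions exist.
\end{prop}
\begin{proof}
We use the extension theorem of Eliashberg and Mishachev \cite{em}: on a foliated manifold, a leafwise framed function given near a closed subset extends to the whole manifold.

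Order the orbit types so that larger stabilizers come first. Let $M_j$ be the union of the first $j$ strata. Suppose that $f$ is defined near $M_j$ and has all its critical points in $M_j$. Let $Y$ be the next stratum. By invariance, $f|_Y$ has no critical point near $M_j$. Apply the extension theorem to the submersion $Y/G\to S$, and lift the result to $Y$.

Extend this function to a tubular neighborhood of $Y$ by adding the squared distance to $Y$. Patch it with $f$ by an invariant partition of unity, in the region where $f|_Y$ is regular. On a small neighborhood of $M_{j+1}$, the result has no critical point outside $M_{j+1}$, and its Hessian is positive definite normally to $Y$.
\end{proof}

Let $\Sigma\subseteq M$ be the critical set, and let $\Sigma_{\mathrm b}\subseteq\Sigma$ be the set of birth-death points. The equivariant splitting lemma and the usual normal forms (see \cite{ce,ig87,ig}) give the following equivariant fiberwise charts. In each of them, $f_*$ is a function on the base of the chart, $W$ is a Euclidean bundle, and $u\in\R^i$ is given by the framing.

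\emph{Birth charts} have radius $r$ and are defined over a local diffeomorphism $\Sigma_{\mathrm b}\times(-a_0,a_0)\to S$. With $a$ the second coordinate and $(x,u,w)\in\R\times\R^i\times W$,
\begin{equation}
f=f_*+\frac{x^3}3-ax+\frac{|w|^2-|u|^2}2\;.
\end{equation}

\emph{Morse charts} have radius $r_1$ and are centered on the critical points outside the zone $a<a_0/2$. In them,
\begin{equation}
f=f_*+\frac{|w|^2-|u|^2}2\;.
\end{equation}
For $a_0/2\leqslant a<a_0$, they come from the birth chart, by replacing $x$ with a Morse coordinate $y=y(x,a)$ near $x=\pm\sqrt a$. We take $r$ small, then $a_0\ll r^2$, then $r_1\ll a_0$.

For auxiliary purposes, we also allow components of $\Sigma$ that consist of non-degenerate local maxima without a framing. In the chart of such an \emph{unframed maximum}, $w$ is absent and $u$ takes values in a Euclidean bundle with a given compact structure group.

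\subsection{Morse models}

Continue the two sheets $x=\sqrt a$ and $x=-\sqrt a$ as two separate sheets $e_0$ and $e_1$ over all of $\Sigma_{\mathrm b}\times(-a_0,a_0)$. Their indices are $i$ and $i+1$. The points of the sheets of $\Sigma\setminus\Sigma_{\mathrm b}$, so continued, are called \emph{generators}.

Let $V_s$ be the sum, over the generators $e$ above $s$, of the fiber of $F$ at the center of the chart, placed in degree $\mathrm{ind}(e)$. At an unframed maximum, we tensor with the orientation line. The bundle $V$ has a flat connection $\nabla^V$ and a flat metric $g^V$. Its rank jumps at $a=-a_0$. We also write $e$ for a flat local section of the corresponding summand.

Fix a small $\e>0$. Let the \emph{level} $\ell(e)$ be the critical value, except in the zone $a<\e$. There we choose $\ell(e_j)-f_*$ to be smooth functions of $a$, bounded by $\e$, with $\ell(e_0)<\ell(e_1)$.

Let $b$ be a continuous function on $S$. A local section of $\mathscr C=\F\oplus V[1]$, with coefficients in forms on $S$, has \emph{level $\geqslant b$} if it vanishes where $f<b$ and on the generators with $\ell<b$. An operator has \emph{shift $\geqslant\gamma$} if it maps level $\geqslant b$ to level $\geqslant b+\gamma$ for all $b$.

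A superconnection $\bA$ on $\mathscr C$ that equals $d^M$ on $\F$ consists of a superconnection $A^V$ on $V$ and a map $I:V\to\F$. It is flat if and only if $A^V$ is flat and $I$ is a chain map. We first define an approximately flat one, $\bA_0=(A_0^V,I_0)$.

Let $\theta$ be a smooth function rising from $0$ to $1$ in $[-\e,\e]$, and set $\Phi=d\theta(u_i)\wedge\cdots\wedge d\theta(u_1)$. At an unframed maximum, let $\Phi$ be the Thom form given by a connection and by an equivariant Thom form supported in $|u|\leqslant C\e$. Let $\chi$ be a cut-off function of $|w|$, or of $(x,|w|)$ in a birth chart. It equals $1$ up to one eighth of the radius and vanishes beyond one quarter. In a Morse chart, set
\begin{equation}\label{eq-loc1}
A_0^Ve=0\;,\qquad I_0e=\chi\Phi\,e\;.
\end{equation}
In a birth chart, set
\begin{equation}\label{eq-loc2}
A_0^Ve_0=e_1\;,\qquad I_0e_0=\eta\,e_0\;,\qquad I_0e_1=(d\eta)\,e_0\;,\qquad \eta=\sigma(a)\theta_a(x)\chi\Phi\;.
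\end{equation}
Here $\sigma$ rises from $0$ to $1$ in $[-2\e,-\e]$. The function $\theta_a$ is smooth in $a$ and rises from $0$ to $1$ within distance $C\e$ of $-\sqrt{\max(a,0)}$. For $a\geqslant a_0/2$, it is $\theta(y)$.

For $a\geqslant a_0/2$, the formulas \eqref{eq-loc1} and \eqref{eq-loc2} differ by an operator of shift $\geqslant c$. We interpolate between them for $a_0/2\leqslant a\leqslant3a_0/4$, and use \eqref{eq-loc1} beyond. Formula \eqref{eq-loc2} is flat, and $d\chi\wedge\Phi$ in \eqref{eq-loc1} has level $\geqslant\ell(e)+c$. Hence
\begin{equation}
\bA_0\text{ has shift}\geqslant-C\e\;,\qquad \bA_0^2\text{ has shift}\geqslant c\;.
\end{equation}

\begin{defn}
A \emph{Morse model} is an invariant flat superconnection $\bA$ of total degree $1$ on $\mathscr C$, equal to $d^M$ on $\F$, with two properties. First, $\bA-\bA_0$ has shift $\geqslant c$, for a constant $c>0$ fixed before $\e$. Second, the pairs $(e_0,e_1)$ with $a\leqslant-a_0/2$ are direct summands on which $\bA=\bA_0$. We always take $\e$ sufficiently small.
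\end{defn}

Thus the rank of $V$ changes only by acyclic direct summands.

\begin{prop}\label{prop-model}
Morse models exist. For every Morse model, there is an $\Omega^\bullet(S)$-linear operator $\Lambda$ of shift $\geqslant-C\e$, continuous in the smooth topology, such that $[\bA,\Lambda]=1$. In particular, $I$ identifies the cohomology of $V$ with $H$.
\end{prop}
\begin{proof}
\textbf{Step 1.} Let $\bB$ be an invariant superconnection of total degree $1$ such that $\bB-\bA_0$ has shift $\geqslant c$ and $\bB^2$ has shift $\geqslant\gamma\geqslant c$. We construct an invariant $\Lambda$ of degree $-1$ and shift $\geqslant-C\e$ such that $1-[\bB,\Lambda]$ has shift $\geqslant\gamma-C\e$.

We use the following identity. If $P=1-[\bB,\Lambda_1]$ and $P_j=1+P+\dots+P^{j-1}$, then
\begin{equation}\label{eq-neumann}
1-[\bB,\Lambda_1P_j]=P^j+\Lambda_1[\bB,P_j]\;,\qquad[\bB,P]=-[\bB^2,\Lambda_1]\;.
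\end{equation}

Work first over a small ball in $S$. Let $C'\e$ bound both the loss of level under $\bA_0$ and the distance between critical values and levels. The number of generators in a fiber is bounded. So we can choose constants $b_1<b_2<\cdots$, spaced at most $C\e$ apart and covering the range of $f$, which stay at distance more than $C'\e$ from all levels. They are regular values, and $\bB$ preserves the filtration by the conditions ``level $\geqslant b_j$''.

A graded piece consists of the generators with level in $[b_j,b_{j+1}]$, and of the forms on the slab $b_j\leqslant f\leqslant b_{j+1}$ that vanish to infinite order on its lower boundary. On it, $\bB$ acts as $\bA_0$. This piece is fiberwise acyclic. Indeed, by Morse theory, the relative cohomology of a thin slab is a sum of contributions of the charts. A single critical point contributes its Thom class, which is the class of $I_0e$. A birth chart with both generators in the slab contributes nothing, and there $A_0^Ve_0=e_1$.

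Trivialize the slabs over the ball. The de Rham complex of a slab is continuously homotopy equivalent to its cohomology. Hence the graded pieces have continuous fiberwise contractions depending smoothly on $s$. By Seeley's extension theorem \cite{se}, the filtration splits continuously, so these contractions lift to an operator $\Lambda_1$ preserving the filtration.

Now $P$ is the sum of an operator that raises the filtration and of one that preserves it and has positive degree on $S$. So $P$ is nilpotent. Any product of operators preserving the filtration has shift $\geqslant-C\e$. By \eqref{eq-neumann}, $\Lambda_1P_j$ solves the problem over the ball for large $j$.

Patch the local solutions by a partition of unity, and call the result $\Lambda_1$ again. The new $P$ is the sum of an operator of shift $\geqslant\gamma-C\e$ and of one of positive degree on $S$ and shift $\geqslant-C\e$. Apply \eqref{eq-neumann} with $j=\dim S+1$, and average over $G$.

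If the pairs with $a\leqslant a'\leqslant-2\e$ are direct summands on which $\bB=\bA_0$, we use their obvious contraction in the local step. Then $\Lambda$ respects the splitting for $a\leqslant a'-\e$.

\smallskip
\textbf{Step 2.} Suppose that $\bB=d^M$ on $\F$, and set $\bB'=\bB-\Lambda\bB^2$. Then $\bB'=d^M$ on $\F$, and
\[
\bB'^2=\big(1-[\bB,\Lambda]\big)\bB^2+(\Lambda\bB^2)^2
\]
has shift $\geqslant2\gamma-C\e$. Start from $\bA_0$ and iterate. After a number of steps independent of $\e$, the shift exceeds the oscillation of $f$ and $\ell$, so the square vanishes. This gives a Morse model. Step 1, applied to a model with large $\gamma$, gives its contraction.
\end{proof}

\subsection{Construction}

Let $p$ be the path $e^{-2T\ell}g^V$, with $T$ decreasing from $\infty$ to $0$, followed by the tail at $g^V$.

\begin{defn}\label{def-top}
The \emph{equivariant topological torsion form} is
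\[
\T_g^\tp(g^H)=-\varphi\,\beta_h(p)^{[>0]}\;.
\]
We write $\T_g^\tp$ when $g^H$ is the $L^2$-metric.
\end{defn}

The integral converges. Indeed, $A^V-\nabla^V$ strictly raises $\ell$, so in a unitary frame $X$ is the diagonal matrix $-T\,d\ell$ up to exponentially small terms.

The jumps of the rank are invisible, for the following reason. Consider a block of one or two generators on which $A^V=A^V_0$. On the product of $S$ with the parameters, $X^{[>0]}$ is diagonal, and its entries are at most two scalar $1$-forms. Therefore
\begin{equation}\label{eq-block}
\text{such a block contributes nothing to }\beta_h^{[>0]}\text{ or }\beta_{h_m}^{[>0]}\;.
\end{equation}
For the same reason, Lemma \ref{lem-cone} applies to $V$.

The forms $\T_g^\tp(g^H)$ and $\T_g(g^H)$ have the same differential. As in \S\ref{sub-an}, we may start the tail at $t^Ne^{-2T\ell}g^V$ without changing $\T_g^\tp(g^H)$ modulo exact forms, and \eqref{eq-prop} holds for $p$. Thus
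\begin{equation}
D(M,f)=\nu_k\big[\T_g(g^H)-\T_g^\tp(g^H)\big]^{[2k]}\in H^{2k}(S,\C)
\end{equation}
is independent of $g^H$, $T^HM$ and $g^{TZ}$.

\section{Comparison}

\subsection{Reduction to local terms}

We choose $T^HM$ and $g^{TZ}$ adapted to the charts. In the variables $(u,w)$, they are given by a Euclidean connection and the Euclidean metric. In the variable $x$, they depend only on $(x,a)$, and agree with those of the Morse charts on the overlap.

For $T\geqslant1$, let $X_T$ be the operator of the metric $e^{-2Tf}g^\F\oplus e^{-2T\ell}g^V$. We write it in the unitary frames obtained by multiplying by $e^{-Tf}$ and $e^{-T\ell}$. For $\F$ alone, it is
\begin{equation}\label{eq-XT}
X_T=X_0+\frac T2\big(i_{\nabla f}-d^Zf\wedge\big)-T\,d^Hf\;,
\end{equation}
where $d^Hf$ is the horizontal differential. In these frames, $I_0=O(e^{C\e T})$ and $\bA-\bA_0=O(e^{-cT})$.

Set $z_0=e^{-\sqrt\e\,T}$ and $t_0=z_0^{-2}$. Apply Lemma \ref{lem-cone} to $t_0^N$ times the above metric. Up to the factor $-\nu_k\Gamma(m)\Gamma(m+k)^{-1}\varphi$, the class $D(M,f)$ is represented for every $T$ by
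\begin{equation}\label{eq-four}
\beta_1-\beta_2+\beta_3+\beta_4\;.
\end{equation}
Here
\begin{itemize}
\item[-] $\beta_1$ belongs to the path $t^Ne^{-2Tf}g^\F$, $0<t\leqslant t_0$;
\item[-] $\beta_2$ belongs to the path $t_0^Ne^{-2T'\ell}g^V$, with $T'$ going from $\infty$ to $T$;
\item[-] $\beta_3$ belongs to the path $0<\lambda\leqslant1$ on the cone;
\item[-] $\beta_4$ belongs to the tail of the cone.
\end{itemize}

\begin{lem}\label{lem-tails}
As $T\to\infty$, the forms $\beta_2$ and $\beta_4$ tend to $0$.
\end{lem}
\begin{proof}
In $\beta_2$, replacing $A^V$ by $A_0^V$ changes the integrand by $O(e^{-cT'+C\sqrt\e\,T})$. After this replacement it vanishes, by \eqref{eq-block}.

For $\beta_4$, let $-\mu^2$ be an eigenvalue of $(X_T^{[0]})^2$ on the cone, with $0\leqslant\mu\leqslant1$. The eigenspace is an acyclic subcomplex, so it contains a closed vector $v\neq0$. We have $v=\bA^{[0]}\Lambda^{[0]}v$, hence $\|v\|\leqslant2\mu\|\Lambda^{[0]}v\|$ in the weighted norm.

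By elliptic regularity, each weighted $C^l$-norm of $v$ is $O(e^{C\e T})\|v\|$, with $C$ independent of $l$. Cut $v$ into pieces on each of which $f$, or $\ell$, varies by at most $\e$. The continuity and the shift of $\Lambda$ give $\|\Lambda^{[0]}v\|=O(e^{C\e T})\|v\|$. Thus $\mu^{-1}=O(e^{C\e T})$.

The same bound follows for the resolvents $(z\pm X_T^{[0]})^{-1}$, $0<z\leqslant1$, in the Schatten norm of order $n+1$. By \eqref{eq-radial}, $\beta_4=O(z_0^{2m}e^{C\e T})$, which tends to $0$ for small $\e$.
\end{proof}

For an invariant function $\psi$ on $M$, set
\begin{equation}\label{eq-b1}
\beta_1(\psi)=\mathrm{FP}\int_{z_0}^\infty z^{2k}\str\Big[\psi g\Big(N-\frac n2\Big)h_m'(X_T/z)\Big]^{[2k]}\frac{dz}z\;,
\end{equation}
with $X_T$ as in \eqref{eq-XT}. For fixed $T$, the integrand has an expansion in powers of $z$ at infinity, and $\mathrm{FP}$ denotes the finite part. By \eqref{eq-even} and \eqref{eq-radial}, $\beta_1(1)=\beta_1$.

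\subsection{Regular points}

We call a function of $T$ \emph{negligible} if it is the sum of a finite linear combination of the $T^d$ and $T^d\log T$ with $d\geqslant1$, and of a function tending to $0$. For forms, or in the presence of a parameter, we require continuous coefficients and uniform convergence. A non-zero constant is not negligible. So we can fix a linear functional $\LIM$ on all functions of $T$ that vanishes on the negligible ones and satisfies $\LIM1=1$.

\begin{lem}\label{lem-reg}
If the support of $\psi$ does not meet $\Sigma$, then $\beta_1(\psi)$ is negligible.
\end{lem}
\begin{proof}
\textbf{Step 1.} The operator $h_m'(X_T/z)$ is a linear combination of $z^{2l}(z^2-X_T^2)^{-l}$ for $l=m,m+1$. Give $z$ and $T$ order one. Then $z^2-X_T^2$ is a differential operator of order two, polynomial in $(z,T)$, with scalar principal symbol
\[
z^2+\tfrac14\big(|\xi|^2+T^2|d^Zf|^2\big)\;.
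\]
Near the support of $\psi$, it is elliptic with parameter $(z,T)\in\R^2$ (see \cite[\S9]{sh}). The homogeneous components of the symbol of its parametrix are rational in $(\xi,z,T)$. So they are homogeneous under multiplication by $-1$ as well.

Apply stationary phase along the fixed point set of $g$. Each term is the integral, over the covectors tangent to $Z_g$, of a derivative of such a component. Each derivative in $\xi$ lowers the degree by one and changes the parity. Hence the coefficient of $dz/z$ in \eqref{eq-b1} has an expansion
\[
\sum_Y\sum_{j\geqslant0}b_{Y,j}(z,T)\;,
\]
where $Y$ runs over the components of $M_g$. Let $n_Y$ be the fiber dimension of $Y$. The term $b_{Y,j}$ is positively homogeneous of degree $n_Y+2k-j$. It is even in $z$, is divisible by $z^{2m+2k}$, and satisfies
\begin{equation}\label{eq-parity}
b_{Y,j}(z,-T)=(-1)^jb_{Y,j}(z,T)\;.
\end{equation}

After the terms of non-negative degree, the remainder is
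\[
O\big(z^{2m+2k}(z+T)^{-2m-2k-1}\big)+O\big((z+T)^{-2}\big)\;.
\]
The second bound accounts for the error of the parametrix. It holds for all $z>0$, because the components of degree $\leqslant2k$ of $z^{2l+2k}(z^2-X_T^2)^{-l}$ are bounded by a polynomial in $z+T$. Since $|\log z_0|\leqslant T$, the integral of the remainder tends to $0$.

\smallskip
\textbf{Step 2.} The Hodge star identifies $\F$ with $\Omega^\bullet(Z,F\otimes o(TZ))$, where $o(TZ)$ is the orientation line. As $F$ is unitary, it exchanges $d^M$ with its adjoint and $T$ with $-T$, up to signs that do not affect even degrees on $S$ (compare \cite[Thm. 3.26]{bl}). It multiplies the supertrace by $(-1)^n$ and $N-n/2$ by $-1$. Along $Y$, the element $g$ acts on $o(TZ)$ by $(-1)^{n-n_Y}$. The coefficients $b_{Y,j}$ are local, so
\begin{equation}\label{eq-dual}
b_{Y,j}(z,-T)=(-1)^{n_Y+1}b_{Y,j}(z,T)\;.
\end{equation}

By \eqref{eq-parity} and \eqref{eq-dual}, only terms of odd degree $d$ occur. In particular, there is no term of degree $0$. The substitution $z\mapsto Tz$ shows that a term of degree $d\geqslant1$ contributes a combination of $T^d$ and $T^d\log T$, up to $o(1)$.
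\end{proof}

\subsection{Morse and birth charts}

For a chart $U$, let $\rho_U$ be a fixed cut-off function of the norms of the coordinates. It equals $1$ up to half the radius and vanishes beyond three quarters. Let $\Pi_U$ be the projection onto the generators of $U$. Let $\beta_3(U)$ be $\beta_3$ with $\Pi$ replaced by $\Pi_U$, and set $B_T(U)=\beta_1(\rho_U)+\beta_3(U)$.

Let $\kappa(a)$ have compact support in $(-a_0,a_0)$ and equal $1$ for $|a|\leqslant3a_0/4$. Give a birth chart the weight $\kappa_U=\kappa(a)$. Give a Morse chart the weight $\kappa_U=1-\kappa(a)$ on the overlap, and $1$ elsewhere. Then $1-\sum_U\kappa_U\rho_U$ vanishes near $\Sigma$. By Lemmas \ref{lem-tails} and \ref{lem-reg}, the form \eqref{eq-four} equals
\begin{equation}\label{eq-sum}
\sum_U\kappa_UB_T(U)+\text{a negligible form}\;.
\end{equation}

The \emph{type} of a chart preserved by $g$ consists of its kind, its index and the representation of $g$ on $W$. Its structure group $K$ is the centralizer of $g$ in the orthogonal group of $W$. For an unframed maximum, the type consists of the representation of $g$, the structure group $K$ and the equivariant Thom form. Let $R$ be the curvature of the $K$-connection.

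\begin{lem}\label{lem-chart}
Up to $o(1)$, the form $B_T(U)$ vanishes if $g$ does not preserve $U$. Otherwise it equals
\begin{align*}
&\tr^F[g]\,Q_T(R)&&\text{in a Morse chart,}\\
&\tr^F[g]\big(q_T(a,R)+df_*\wedge da\wedge q'_T(a,R)\big)&&\text{in a birth chart.}
\end{align*}
Here $Q_T$, $q_T$ and $q_T'$ are $K$-invariant polynomials in $R$. They depend only on the type of $U$ and on the radii, cut-off functions and constants chosen above.
\end{lem}
\begin{proof}
\textbf{Step 1.} Expand $(z\pm X)^{-1}$ as a finite geometric series in $X^{[>0]}$. In $\beta_3(U)$, write the trace as the integral of its $\lambda$-derivative, which removes the factor $1/\lambda$. (By \eqref{eq-block}, its value at $\lambda=0$ vanishes once $\bA$ is replaced by $\bA_0$.) All integrands become traces of products of a bounded number of resolvents $\mathscr R=(z\pm X^{[0]})^{-1}$ and bounded operators.

For $z\geqslant z_0$, each factor is $O\big(e^{C\sqrt\e\,T}(1+z)^C\big)$. The resolvents satisfy this bound in the Schatten norm of order $n+1$. So, for small $\e$, an error $O(e^{-c(T+z)})$ in one factor contributes $o(1)$.

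In particular, we may replace $\bA$ by $\bA_0$ in $\beta_3$, where $z=z_0$. This also removes the factor $1/\lambda$ legitimately: we subtract the value at $\lambda=0$ for each chart, and by \eqref{eq-even} these values sum to zero. We understand $\beta_3(U)$ with this subtraction.

\smallskip
\textbf{Step 2.} Consider the shell between three quarters of the radius of $U$ and its boundary. There $|d^Zf|\geqslant c$, and the shell does not meet the support of $I_0$. For large $T$ and $v$ supported in the shell,
\begin{equation}\label{eq-agmon}
\|(z\pm X^{[0]})v\|^2=z^2\|v\|^2+\|X^{[0]}v\|^2\geqslant c(z+T)^2\|v\|^2\;.
\end{equation}

Take a thin layer of the shell, and let $v=\mathscr Rv_0$ with $v_0$ supported on its inner side. The generators of $U$ count as lying on the inner side. Let $\chi_1$ be a cut-off function supported in the layer. Let $\phi\geqslant0$ have small gradient, vanish on the support of $d\chi_1$, and be positive in the middle of the layer. Applying \eqref{eq-agmon} to $e^{(z+T)\phi}\chi_1v$, we find that $v$ is $O(e^{-c(z+T)})\|v\|$ in the middle of the layer.

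Cut $v$ off there. The result is supported in $U$, and solves $(z\pm X^{[0]})v=v_0$ up to an error of the same size. It therefore approximates $\mathscr Rv_0$ for every operator that agrees with ours on $U$.

Use one layer for each resolvent in a product. The other factors do not move supports across the layers. Thus, up to admissible errors, the product applied to $\rho_U$ or $\Pi_U$ takes values supported in $U$, and depends only on the data in $U$. If $g$ does not preserve $U$, then $gU$ is disjoint from $U$, and the trace vanishes up to these errors.

\smallskip
\textbf{Step 3.} Suppose that $g$ preserves $U$. Embed the model chart in a closed $K\times\langle g\rangle$-manifold. Extend $f-f_*$, the metric and the horizontal lift of $\partial/\partial a$ invariantly, in any way. By Step 2, we may compute on the associated fibration, keeping only the generators of $U$.

There, $X_T$ is a polynomial in $R$, $da$ and $df_*$, with $K$-equivariant coefficients depending only on $a$, $T$ and $\lambda$. The bundle $F$ contributes the factor $\tr^F[g]$. Taking the part of degree $2k$ gives the stated forms.
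\end{proof}

The term $\kappa(a)\,df_*\wedge da\wedge q'_T(a,R)$ is the differential of a compactly supported form on the base of the birth chart. So we may drop it from \eqref{eq-sum}.

Multiply $\LIM Q_T$ by the factor stated before \eqref{eq-four}. We obtain a characteristic class of $K$-bundles. We denote it by $Q_i(W)$ for a framed Morse chart of index $i$, and by $Q_{\max}$ for an unframed maximum.

Below, we use finitely many auxiliary fibrations, since finitely many cycles suffice to separate the invariant polynomials of a given type and degree. We take the same radii, cut-off functions, $m$ and $\e$ for all of them and for $M$.

\begin{lem}\label{lem-birth}
The coefficients of $\kappa(a)q_T(a,\cdot)$ are negligible, uniformly in $a$. Moreover,
\begin{equation}\label{eq-cancel}
Q_{i+1}(W)=-Q_i(W\oplus\R)\;.
\end{equation}
\end{lem}
\begin{proof}
Let $W$ be a bundle of the given type over a closed manifold $B$. Over $B\times[-a_0,a_0]$, consider $\mathbb S(\R^i\oplus W\oplus\R^2)$, with the height function of the last coordinate. The unit vector of the preceding coordinate is a regular point fixed by $K$ and $g$. Near it, insert Cerf's standard birth \cite{ce}, which is invariant under the orthogonal group of $W$. As $r$ and $a_0$ are small, the resulting function has a minimum, an unframed maximum and our birth chart, and no other critical point.

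Let $\varsigma$ be a $2k$-cycle in $B$. The integral of the class $D$ over $\varsigma\times\{a\}$ does not depend on $a$. Neither do the contributions of the two extrema to \eqref{eq-sum}, up to $o(1)$. So the contribution of the pair $(e_0,e_1)$ is independent of $a$, up to a term that is uniformly negligible. It vanishes at $a=-a_0$. Varying $B$ and $\varsigma$, we see that it is negligible as a polynomial, uniformly in $a$.

Near $a=a_0$, this contribution is the sum of the two Morse polynomials. Hence that sum is negligible, which gives \eqref{eq-cancel}. Subtracting it with the weight $1-\kappa$ gives the first assertion.
\end{proof}

\begin{prop}\label{prop-local}
For an invariant framed function,
\begin{equation}\label{eq-local}
D(M,f)=\int_{Z_g}e(TZ_g)\,\tr^F[g]\,Q_0\big(TZ|_{M_g}\big)\;.
\end{equation}
\end{prop}
\begin{proof}
Integrate \eqref{eq-sum} over a cycle and apply $\LIM$. By Lemmas \ref{lem-chart} and \ref{lem-birth}, only the Morse charts centered on $M_g$ remain. By \eqref{eq-cancel}, a framed chart of index $i$ contributes
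\[
(-1)^i\kappa_U\tr^F[g]\,Q_0(\R^i\oplus W)\;,\qquad \R^i\oplus W=TZ\;.
\]
The two sheets of a birth chart carry the same connection and opposite signs, so the weights $\kappa_U$ can be omitted.

Thus $D(M,f)$ is the direct image of $\tr^F[g]\,Q_0(TZ)$ under $\Sigma\cap M_g\to S$, each sheet counted with the sign $(-1)^i$. The manifold $\Sigma\cap M_g$ is the transverse zero set of the section $\nabla f$ of $TZ_g$. The Hessian is positive normally to $Z_g$, so $i$ is also the index in $Z_g$. The Poincar\'e-Hopf formula now gives \eqref{eq-local}.
\end{proof}

If $f$ has unframed maxima, the same proof expresses $D(M,f)$ as the direct image over the framed part of $\Sigma\cap M_g$, plus a term $\tr^F[g]\,Q_{\max}$ for each unframed maximum in $M_g$.

\subsection{Proofs of Theorems \ref{thm-main}, \ref{thm-lie}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The real Euler class vanishes in odd rank. By Proposition \ref{prop-local}, it is enough to show that $Q_0(W)=J_g(W)^{[2k]}$ whenever the $g$-fixed part of $W$ has even rank. We may assume that $W\neq0$. We work over the base of $W$, with the group $\langle g\rangle$, trivial coefficients and the flat $L^2$-metrics of round spheres on cohomology.

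\smallskip
\textbf{Step 1.} The height function of a sphere bundle has an explicit Morse model. We take $A^V=\nabla^V$, and let $I$ send the minimum to $1$ and the maximum to its Thom form. The topological torsion of this model is zero.

Apply this to $\mathbb S(W\oplus\R^2)$. At the maximum, use the Thom form $d\theta(y)\wedge\Phi_W$ of $W\oplus\R$, where $\Phi_W$ is a Thom form of $W$. Theorem \ref{thm-bg}(b) gives
\begin{equation}\label{eq-s1}
Q_0(W\oplus\R)+Q_{\max}=2J_g(W)^{[2k]}\;.
\end{equation}

\smallskip
\textbf{Step 2.} Let $M_1=\mathbb S(W\oplus\R)$. Let $f_1$ be an invariant framed function on $M_1$, and let $f_2$ be the height function. For any characteristic class $Q$, the Poincar\'e-Hopf formula for $f_2$ gives $\int_{Z_g}e(TZ_g)Q(TZ)=2Q(W)$. Hence
\begin{equation}\label{eq-s2}
D(M_1,f_1)=2Q_0(W)\;.
\end{equation}

On $M_1\times\mathbb S^1$, consider
\[
f=(1-b)f_1+bf_2+\vartheta\;.
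\]
Here $\vartheta\geqslant0$ is a Morse function on $\mathbb S^1$ with one minimum $o_1$, of value $0$, and one maximum $o_2$. The function $b:\mathbb S^1\to[0,1]$ vanishes near $o_1$ and equals $1$ near $o_2$. Take $\vartheta$ large and steep where needed. Then the critical points of $f$ are those of $f_1$ over $o_1$ and those of $f_2$ over $o_2$, and $f>f_1$ away from $o_1$.

Let $(V_1,I_1)$ be a Morse model for $f_1$, and let $(V_2,I_2)$ be the explicit model for $f_2$, with Thom form $\Phi_W$. Let $y$ be the Morse coordinate at $o_2$. Take the direct sum $V_1\oplus V_2[-1]$, mapped to forms by the pull-back of $I_1$ and by $d\theta(y)\wedge I_2$. This is a Morse model for $f$. Indeed, it is flat, and it differs from \eqref{eq-loc1} and \eqref{eq-loc2} only in levels $\geqslant\ell(e)+c$. Therefore $f$ and $f_1$ have the same topological torsion.

The analytic torsion of $M_1$ is exact, by Theorem \ref{thm-bg}(b). That of $M_1\times\mathbb S^1$ vanishes for the product geometry. To see this, decompose into Fourier modes on $\mathbb S^1$. The $0$-forms and $1$-forms of the circle cancel in the term containing the number operator of $M_1$, and the other term vanishes by \eqref{eq-even}. Thus
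\begin{equation}\label{eq-s3}
D(M_1\times\mathbb S^1,f)=D(M_1,f_1)\;.
\end{equation}

\smallskip
\textbf{Step 3.} We compute the left-hand side of \eqref{eq-s3} from the critical points. Those over $o_1$ contribute $2Q_0(W\oplus\R)$, as in \eqref{eq-s2}. Those over $o_2$ contribute $Q_1(W)+Q_{\max}$, and the maximum has the same type as in Step 1. By \eqref{eq-cancel} and \eqref{eq-s1},
\[
D(M_1\times\mathbb S^1,f)=Q_0(W\oplus\R)+Q_{\max}=2J_g(W)^{[2k]}\;.
\]
Together with \eqref{eq-s2} and \eqref{eq-s3}, this gives $Q_0(W)=J_g(W)^{[2k]}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lie}]
Let $G_0$ be the closure of $\langle g\rangle$. It is a compact abelian Lie group, so its elements of finite order are dense. It has finitely many stabilizers on $M$. Hence $O=\{g'\in G_0:M_{g'}=M_g\}$ is an open neighborhood of $g$. By Theorem \ref{thm-main}, it is enough to show that $\T_{g'}$ and the right-hand side of \eqref{eq-main} are continuous in $g'\in O$.

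Decompose $TZ|_{M_g}$ into weight bundles of $G_0$. The non-trivial weights do not take the value $1$ on $O$, and $\partial_sL(\alpha,-k)$ is continuous for $e^{i\alpha}\neq1$. So the right-hand side is continuous.

Up to a constant factor, $\T_{g'}^{[2k]}$ is the integral \eqref{eq-radial} over $(0,\infty)$. As $z\to0$, the coefficient of $dz/z$ is $O(z)$ uniformly in $g'$, since $g'$ enters only as a unitary factor. As $z\to\infty$, it has the expansion of Lemma \ref{lem-reg}, Step 1, with $T=0$ and $z$ as the only parameter. This expansion is locally uniform on $O$, because the fixed point set does not change. Its terms of non-negative degree vanish, by Theorem \ref{thm-bg}(a). So the coefficient is $O(1/z)$ locally uniformly, and dominated convergence gives the continuity of $\T_{g'}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bg} J.-M. Bismut and S. Goette, \emph{Families torsion and Morse functions}, Ast\'erisque \textbf{275} (2001).

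\bibitem{bl} J.-M. Bismut and J. Lott, \emph{Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc. \textbf{8} (1995), 291--363.

\bibitem{bz} J.-M. Bismut and W. Zhang, \emph{An extension of a theorem by Cheeger and M\"uller}, Ast\'erisque \textbf{205} (1992).

\bibitem{bz2} J.-M. Bismut and W. Zhang, \emph{Milnor and Ray-Singer metrics on the equivariant determinant of a flat vector bundle}, Geom. Funct. Anal. \textbf{4} (1994), 136--212.

\bibitem{bu} U. Bunke, \emph{Equivariant torsion and $G$-CW-complexes}, arXiv:dg-ga/9711011.

\bibitem{bfk} D. Burghelea, L. Friedlander and T. Kappeler, \emph{Asymptotic expansion of the Witten deformation of the analytic torsion}, J. Funct. Anal. \textbf{137} (1996), 320--363.

\bibitem{ce} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

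\bibitem{c} J. Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. \textbf{109} (1979), 259--322.

\bibitem{em} Y. Eliashberg and N. Mishachev, \emph{The space of framed functions is contractible}, in: Essays in Mathematics and its Applications, Springer, 2012; arXiv:1108.1000.

\bibitem{fz} L. Fu and Y. Zhang, \emph{A remark on the higher torsion invariants for flat vector bundles with finite holonomy}, preprint.

\bibitem{g1} S. Goette, \emph{Morse theory and higher torsion invariants I}, arXiv:math/0111222.

\bibitem{g2} S. Goette, \emph{Morse theory and higher torsion invariants II}, arXiv:math/0305287.

\bibitem{ig87} K. Igusa, \emph{The space of framed functions}, Trans. Amer. Math. Soc. \textbf{301} (1987), 431--477.

\bibitem{ig} K. Igusa, \emph{Higher Franz-Reidemeister torsion}, AMS/IP Stud. Adv. Math. \textbf{31}, 2002.

\bibitem{ig2} K. Igusa, \emph{Axioms for higher torsion invariants of smooth bundles}, J. Topol. \textbf{1} (2008), 159--186.

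\bibitem{lr} J. Lott and M. Rothenberg, \emph{Analytic torsion for group actions}, J. Differential Geom. \textbf{34} (1991), 431--481.

\bibitem{lu} W. L\"uck, \emph{Analytic and topological torsion for manifolds with boundary and symmetry}, J. Differential Geom. \textbf{37} (1993), 263--322.

\bibitem{m} W. M\"uller, \emph{Analytic torsion and $R$-torsion of Riemannian manifolds}, Adv. Math. \textbf{28} (1978), 233--305.

\bibitem{ohrt} C. Ohrt, \emph{Axioms for higher twisted torsion invariants of smooth bundles}, Algebr. Geom. Topol. \textbf{17} (2017), 3665--3701.

\bibitem{py} M. Puchol and J. Yan, \emph{Generalized Morse functions, excision and higher torsions}, arXiv:2407.17100.

\bibitem{pzz} M. Puchol, Y. Zhang and J. Zhu, \emph{A comparison between the Bismut-Lott torsion and the Igusa-Klein torsion}, arXiv:2105.11985.

\bibitem{se} R. T. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. \textbf{15} (1964), 625--626.

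\bibitem{sh} M. A. Shubin, \emph{Pseudodifferential operators and spectral theory}, 2nd ed., Springer, 2001.

\end{thebibliography}

\end{document}
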